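\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\rr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\snr}[1]{\lvert #1\rvert}
\newcommand{\nr}[1]{\lVert #1\rVert}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}

\title[Vectorial integrals with H\"older coefficients]{The exact gap bound for vectorial integrals with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J47, 35J50, 35B65, 49N60}
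\keywords{Regularity, nonuniform ellipticity, Schauder estimates, elliptic systems}

\begin{document}

\begin{abstract}
We prove Schauder estimates in the plane for vector-valued minima of integrals with $(p,q)$-growth and $\alpha$-H\"older coefficients, with no structure conditions. We also prove gradient higher integrability in every dimension $n$, and continuity of minima for $n=3$, $p\ge 2$. These results hold if $q/p\le 1+\alpha/n$, and we show that this bound is exact for all $n$, $p$ and $\alpha$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{si}
In this paper we determine the range of exponents for which the classical regularity theory of general vectorial integrals with H\"older coefficients survives nonuniform ellipticity. We consider functionals
$$
W^{1,1}(\Omega,\R^{N})\ni w\mapsto \FF(w,\Omega):=\int_{\Omega}F(x,Dw)\dx,
$$
where $\Omega\subset\R^{n}$ is open, $n\ge 2$ and $N\ge 1$. The integrand $F$ and its derivatives $\partial F$, $\partial^{2}F$ in the gradient variable are continuous on $\Omega\times\R^{N\times n}$. With $\ell(z):=(1+\snr{z}^{2})^{1/2}$, we assume that
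\begin{equation}\label{ass}
\begin{cases}
\ L^{-1}\ell(z)^{p}\le F(x,z)\le L\ell(z)^{q}\\
\ L^{-1}\ell(z)^{p-2}\snr{\xi}^{2}\le\langle\partial^{2}F(x,z)\xi,\xi\rangle\le L\ell(z)^{q-2}\snr{\xi}^{2}\\
\ \snr{\partial F(x,z)-\partial F(y,z)}\le L\snr{x-y}^{\alpha}\ell(z)^{q-1}
\end{cases}
\end{equation}
for all $x,y\in\Omega$ and $z,\xi\in\R^{N\times n}$, where $1<p\le q$, $\alpha\in(0,1]$ and $L\ge1$. The gap bound is
\begin{equation}\label{gap}
\frac{q}{p}\le 1+\frac{\alpha}{n}.
\end{equation}
We do not require radial structure, a pointwise bound on the ellipticity ratio, or any hypothesis on the Lavrentiev phenomenon. In this generality full gradient regularity can only be expected in the plane: for $n\ge3$ it fails already for autonomous integrands with $p=q=2$, see \cite{sy}. Our main result shows that in the plane it does hold.

\begin{theorem}\label{t1}
Let $n=2$ and, under assumptions \eqref{ass}-\eqref{gap}, let $u$ be a local minimizer of $\FF(\cdot)$. Then
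$$
Du\in C^{0,\beta}_{\loc}(\Omega,\R^{N\times 2})\qquad\mbox{for all} \ \ \beta<\alpha.
$$
Moreover, there is $\eps_{*}\equiv\eps_{*}(\data)>0$ such that $\nr{Du}_{L^{\infty}(B_{R/2})}\le c(\data,R)$ on every ball $B_{R}\Subset\Omega$ with $R\le1$ and $\FF(u,B_{R})\le\eps_{*}$.
\end{theorem}

The notation is explained in Section \ref{not}. The first half of the proof of Theorem \ref{t1} works in every dimension, and gives the following.

\begin{theorem}\label{t2}
Let $n\ge2$ and, under assumptions \eqref{ass}-\eqref{gap}, let $u$ be a local minimizer of $\FF(\cdot)$. Then
\begin{itemize}
\item $Du\in L^{d}_{\loc}(\Omega,\R^{N\times n})$ for every $d\in[1,\infty)$ such that
\begin{equation}\label{range}
(n-2)(d-p)<2\alpha p,
\end{equation}
and in particular $u\in W^{1,q}_{\loc}(\Omega,\R^{N})$;
\item if $n=3$ and $p\ge2$, then $Du\in L^{d}_{\loc}(\Omega,\R^{N\times 3})$ for some $d>3p/2$. Hence $u$ is locally H\"older continuous, however small $\alpha$ is.
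\end{itemize}
\end{theorem}

Finally, \eqref{gap} cannot be relaxed for any choice of $n$, $p$ and $\alpha$.

\begin{theorem}\label{t3}
Let $N\ge n\ge2$, $p>1$, $\alpha\in(0,1]$, $q/p>1+\alpha/n$ and $\Omega=B_{1}(0)$.
\begin{itemize}
\item For every $d>p$ there are a smooth integrand $F$ satisfying \eqref{ass} and a local minimizer $u$ of $\FF(\cdot)$ such that $Du\notin L^{d}_{\loc}(\Omega,\R^{N\times n})$. If $p<n$, they can be chosen so that $u$ is not locally bounded.
\item If $q\ge2$, there is a bounded field $S\colon\Omega\to\R^{N\times n}$ such that the double phase integrand
\begin{equation}\label{dp}
F(x,z):=\ell(z)^{p}+\snr{x}^{\alpha}\left(1+\langle S(x),z\rangle^{2}\right)^{q/2}
\end{equation}
satisfies \eqref{ass} and, for a suitable linear map $u_{0}$,
\begin{equation}\label{lav}
\min_{w\in u_{0}+W^{1,p}_{0}(\Omega,\R^{N})}\FF(w,\Omega)<\inf_{w\in u_{0}+W^{1,q}_{0}(\Omega,\R^{N})}\FF(w,\Omega).
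\end{equation}
The minimizer is not of class $W^{1,q}$ in any neighborhood of the origin.
\end{itemize}
\end{theorem}

Thus, for $N\ge n$, condition \eqref{gap} is \emph{necessary and sufficient} for each of the following properties of the class \eqref{ass}: all local minima belong to $W^{1,q}_{\loc}$; all local minima are of class $C^{1}$, when $n=2$; all local minima are continuous, when $n=3$ and $2\le p<3$.

We now compare these results with earlier work. For $p=q$, full regularity in the plane goes back to Morrey \cite{mo}, see \cite{km,be} for H\"older coefficients. Functionals with $(p,q)$-growth were introduced by Marcellini \cite{ma}. The bound \eqref{gap}, with strict inequality, appears in the work of Esposito, Leonetti and Mingione \cite{elm}, who proved $W^{1,q}_{\loc}$-regularity in absence of the Lavrentiev phenomenon; see \cite{ko} for global results. Theorem \ref{t2} includes the limiting case. For $\alpha<1$ it also goes past the exponent $np/(n-2\alpha)$ at which finite differences and Sobolev embedding stop.

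Gradient continuity under \eqref{gap} is known for double phase and multi-phase integrals \cite{cm,bcm,do}, and De Filippis \cite{df} proved reverse H\"older inequalities and Calder\'on-Zygmund estimates for the latter. These integrands are pointwise uniformly elliptic, so frozen problems obey homogeneous estimates. This is no longer true for multi-phase energies whose phases act only on some components of the gradient, such as
$$
\ell(z)^{p}+\sum_{\nu}a_{\nu}(x)\,\ell(\mathbb{B}_{\nu}(x)z)^{p_{\nu}},\qquad 2\le p_{\nu}\le q.
$$
Here the sum is finite, the coefficients $a_{\nu}\ge0$ and the linear maps $\mathbb{B}_{\nu}$ are bounded and $\alpha$-H\"older continuous, and the $\mathbb{B}_{\nu}$ may have kernels. Such integrands satisfy \eqref{ass}. Schauder theory without pointwise uniform ellipticity was established by De Filippis and Mingione \cite{dm1,dm2}, who reached the range $q/p<1+\alpha/n$ for scalar minima. Their proofs rely on De Giorgi and Moser iterations for the gradient, which are not available for general systems. For planar vectorial problems, Bildhauer and Fuchs proved full regularity for autonomous integrands with $q<2p$ \cite{bf1}, and for differentiable coefficients with $q<3p/2$ \cite{bf2}. Further autonomous results are in \cite{dkk,bgs} and, for $N=1$, in \cite{sc}. To our knowledge, for general vectorial integrands \eqref{ass} with merely H\"older coefficients, Theorem \ref{t1} was not known for any $q>p$.

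Condition \eqref{gap} is usually called sharp on the basis of the scalar examples in \cite{zh,elm,fmm,bds}. These require $q>p+\alpha\max\{1,(p-1)/(n-1)\}$, and so they match \eqref{gap} only at $p=n$. In fact the standard double phase functional has no Lavrentiev gap when $q\le p+\alpha$ \cite{bugs}, which is a larger range than \eqref{gap} if $p<n$. Theorem \ref{t3} shows that for vectorial problems \eqref{gap} is the true threshold for every $p$. Both examples are built on the singular map of De Giorgi \cite{dg}. The first has standard $p$-growth, and $q$ enters only through $\eqref{ass}_{3}$. The second uses the duality argument of \cite{zh,bds}.

The proof of Theorems \ref{t1}-\ref{t2} rests on two observations. The first concerns a fractional Caccioppoli inequality of the type used in \cite{elm,cm,df}. Its right-hand side has two terms. The one due to the coefficients is rough, but it is small on small balls. The one due to the cut-off is large, but it carries a full derivative. We keep them apart and use the inequality on exit time balls, as in nonlinear Calder\'on-Zygmund theory \cite{km,am}, comparing the level $\lambda$ with a \emph{power} of $\lambda$. This makes the inequality self-improving, and in the plane it gives every finite exponent.

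The second observation leads from there to the Lipschitz bound. If the ellipticity ratio of a frozen planar problem is at most $K$, its excess decays with an exponent of order $K^{-1/2}$ and a constant of order $K$. Campanato's iteration would then need radii that are exponentially small in $\sqrt{K}$. We iterate the second order energy instead of the excess. Thanks to its div-curl structure, this energy passes from one comparison map to the next \emph{with constant one}, see Lemma \ref{transfer}. All losses are then polynomial in $\nr{Du}_{L^{\infty}}$ and can be reabsorbed, as in \cite{bm,dm1}.

We do not know whether \eqref{range} is optimal for $n\ge3$, and we do not treat integrands that degenerate at $z=0$.

\subsubsection*{Organization of the paper} Section \ref{pre} fixes the notation and contains some auxiliary lemmas. Section \ref{fro} deals with frozen problems in the plane. Theorems \ref{t2}, \ref{t1} and \ref{t3} are proved in Sections \ref{hi}, \ref{sch} and \ref{cex} respectively.

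\section{Preliminaries}\label{pre}
\subsection{Notation}\label{not}
The letter $c$ stands for a constant not smaller than one that may change from line to line. We write $B_{r}(x_{0})$, or simply $B_{r}$, for the open ball with center $x_{0}$ and radius $r$, and $(g)_{B}:=\fint_{B}g\dx$. Finite differences are denoted by $\tau_{h}g(x):=g(x+h)-g(x)$. Assumptions \eqref{ass} become weaker as $q$ increases. Therefore, in the proofs of Theorems \ref{t1}-\ref{t2} we may and do assume that
\begin{equation}\label{theta}
q=p(1+\theta),\qquad \theta:=\alpha/n,
\end{equation}
and we set $\data:=(n,N,p,\alpha,L)$. By $\eqref{ass}_{1}$ and convexity, $\snr{\partial F(x,z)}\le c\ell(z)^{q-1}$.

\begin{definition}
A map $u\in W^{1,1}_{\loc}(\Omega,\R^{N})$ is a local minimizer of $\FF(\cdot)$ if, for every ball $B\Subset\Omega$, we have $\FF(u,B)<\infty$ and $\FF(u,B)\le\FF(w,B)$ for all $w\in u+W^{1,1}_{0}(B,\R^{N})$.
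\end{definition}

\subsection{On fractional differentiability}
For $a\in(0,1)$ we set $\chi(a):=n/(n-2a)$. We need a weak type Sobolev embedding that distinguishes between two rates of differentiability.

\begin{lemma}\label{weak}
Let $a_{1},a_{2}\in(0,1)$, $A_{1},A_{2}>0$ and $U\in L^{2}(B_{3r})$. Assume that $\fint_{B_{2r}}U^{2}\dx\le A_{2}$ and that
$$
\fint_{B_{2r}}\snr{\tau_{h}U}^{2}\dx\le A_{1}\left(\frac{\snr{h}}{r}\right)^{2a_{1}}+A_{2}\left(\frac{\snr{h}}{r}\right)^{2a_{2}}\qquad\mbox{for all} \ \ \snr{h}\le r.
$$
Then, for all $\mu>0$ and with $c\equiv c(n,a_{1},a_{2})$,
$$
\frac{\snr{B_{r}\cap\{U^{2}>\mu\}}}{\snr{B_{r}}}\le c\left(\frac{A_{1}}{\mu}\right)^{\chi(a_{1})}+c\left(\frac{A_{2}}{\mu}\right)^{\chi(a_{2})}.
$$
\end{lemma}
\begin{proof}
By scaling we take $r=1$. For $x\in B_{1}$ and $j\ge1$, let $U_{j}(x)$ be the average of $U$ on $B_{2^{-j}}(x)$. Then $\snr{U_{1}}^{2}\le cA_{2}$, and by Jensen's inequality
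$$
\snr{U_{j+1}(x)-U_{j}(x)}^{2}\le c2^{jn}\sup_{\snr{h}\le2^{1-j}}\int_{B_{2}}\snr{\tau_{h}U}^{2}\dx\le c\sum_{i=1}^{2}A_{i}2^{j(n-2a_{i})}.
$$
Set $\rr:=c_{0}\max_{i}(A_{i}/\mu)^{1/(n-2a_{i})}$, with $c_{0}\ge1$ to be chosen. We must show that $\snr{B_{1}\cap\{U^{2}>\mu\}}\le c\rr^{n}$, which is trivial if $\rr>1/2$. Otherwise pick $J\ge1$ with $\rr\le2^{-J}<2\rr$. Since $n>2a_{i}$, summing a geometric series gives $\snr{U_{J}}^{2}\le c\sum_{i}A_{i}\rr^{2a_{i}-n}\le\mu/4$ in $B_{1}$, provided $c_{0}$ is large. On the other hand,
$$
\int_{B_{1}}\snr{U-U_{J}}^{2}\dx\le c\sum_{i=1}^{2}A_{i}\rr^{2a_{i}}\le c\mu\rr^{n},
$$
and Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{Tools for nonlinear problems}
We set $V(z):=\ell(z)^{(p-2)/2}z$. For $z_{1},z_{2}\in\R^{N\times n}$, $\DD:=\ell(z_{1})+\ell(z_{2})$ and $\gamma>-1$, we have the standard equivalences
\begin{equation}\label{vv}
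\snr{V(z_{1})-V(z_{2})}\approx\DD^{\frac{p-2}{2}}\snr{z_{1}-z_{2}},\qquad \int_{0}^{1}\ell(z_{1}+s(z_{2}-z_{1}))^{\gamma}\,{\rm d}s\approx\DD^{\gamma}.
\end{equation}
They imply that
\begin{equation}\label{uv}
\snr{\ell(z_{1})^{p/2}-\ell(z_{2})^{p/2}}\le c\snr{V(z_{1})-V(z_{2})}.
\end{equation}
Next, fix a smooth function $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[3/2,\infty)$. Define $\psi$ by $\psi''(s)=\zeta(s)s^{p-2}$ and $\psi(0)=\psi'(0)=0$. Then $\psi$ is smooth, convex and nondecreasing, it vanishes on $[0,1]$, and for $j\in\{0,1,2\}$
\begin{equation}\label{psi}
0\le\psi^{(j)}(s)\le cs^{p-j} \ \ \mbox{for} \ s>0,\qquad \psi^{(j)}(s)\ge s^{p-j}/c \ \ \mbox{for} \ s\ge2.
\end{equation}
We shall also use the following iteration lemma \cite[Lemma 6.1]{gi}.

\begin{lemma}\label{iter}
Let $\mathcal{Z}\colon[\rr_{0},\rr_{1}]\to[0,\infty)$ be bounded, and let $A,\gamma\ge0$. If $\mathcal{Z}(\rr)\le\frac12\mathcal{Z}(\rr')+A(\rr'-\rr)^{-\gamma}$ whenever $\rr_{0}\le\rr<\rr'\le\rr_{1}$, then $\mathcal{Z}(\rr_{0})\le c(\gamma)A(\rr_{1}-\rr_{0})^{-\gamma}$.
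\end{lemma}

\section{Regularity theory for frozen problems in the plane}\label{fro}
In this section $n=2$, and $1<p\le q$ are arbitrary. We consider integrands $G\in C^{2}(\R^{N\times2})$ such that
\begin{equation}\label{assg}
\Lambda^{-1}\ell(z)^{p-2}\snr{\xi}^{2}\le\langle\partial^{2}G(z)\xi,\xi\rangle\le\Lambda\min\left\{K\ell(z)^{p-2},\ell(z)^{q-2}\right\}\snr{\xi}^{2}
\end{equation}
for some $\Lambda,K\ge1$. Constants may depend on $N$, $p$, $q$, $\alpha$, $\Lambda$, but \emph{never on $K$}. We call $w\in W^{1,p}(B_{r},\R^{N})$ $G$-harmonic if it minimizes $\int_{B_{r}}G(Dw)\dx$ with respect to its own boundary values.

Since $G$ has standard $p$-growth, classical planar theory applies: $G$-harmonic maps belong to $C^{1}\cap W^{2,2}_{\loc}$. See \cite{mo}, \cite[Chapter 8]{gi}, and the case $p=q$ of \cite{bf1}. We use this fact only qualitatively. It shows that the fields $\partial^{2}G(Dw)DD_{s}w$, $s\in\{1,2\}$, are locally square integrable and divergence free. We define
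$$
e(w):=\sum_{s=1}^{2}\langle\partial^{2}G(Dw)DD_{s}w,DD_{s}w\rangle,\qquad\mbox{so that}\qquad \snr{DV(Dw)}^{2}\le c\,e(w).
$$
The first lemma is Morrey's Dirichlet growth argument, with the dependence on $K$ made explicit.

\begin{lemma}\label{auto}
Let $w$ be $G$-harmonic in $B_{r}$. There is $c_{1}\ge1$ such that, with $\omega:=\alpha/(c_{1}\sqrt{K})$,
\begin{align}
\int_{B_{3r/4}}e(w)\dx&\le c\fint_{B_{r}}\min\left\{K\ell(Dw)^{p},\ell(Dw)^{q}\right\}\dx,\label{a1}\\
\int_{B_{\rr}(y)}e(w)\dx&\le\left(\frac{\rr}{\rr'}\right)^{\omega}\int_{B_{\rr'}(y)}e(w)\dx\qquad\mbox{if} \ \ B_{\rr}(y)\subset B_{\rr'}(y)\Subset B_{r},\label{a2}\\
\sup_{B_{r/2}}\ell(Dw)^{p}&\le cK^{2}\fint_{B_{r}}\ell(Dw)^{p}\dx.\label{a3}
\end{align}
\end{lemma}
\begin{proof}
Estimate \eqref{a1} follows by testing the differentiated system with $\eta^{2}D_{s}w$, where $\eta$ is a standard cut-off function, and using the Cauchy-Schwarz inequality for the form $\partial^{2}G(Dw)$.

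Set $E(\rr):=\int_{B_{\rr}(y)}e(w)\dx$. For almost every $\rr$ and every $z_{0}\in\R^{N\times2}$, the differentiated system gives
$$
E(\rr)=\sum_{s=1}^{2}\int_{\partial B_{\rr}(y)}\langle\partial^{2}G(Dw)DD_{s}w,(D_{s}w-z_{0}e_{s})\otimes\nu\rangle\,{\rm d}\mathcal{H}^{1},
$$
where $\nu$ is the outer normal. Let $z_{0}$ be the value of $Dw$ at a minimum point of $\snr{Dw}$ on $\partial B_{\rr}(y)$. On this circle $\ell(z_{0})\le\ell(Dw)$, so \eqref{vv} yields
$$
\ell(Dw)^{p-2}\snr{Dw-z_{0}}^{2}\le c\snr{V(Dw)-V(z_{0})}^{2}\le c\rr\int_{\partial B_{\rr}(y)}\snr{DV(Dw)}^{2}\,{\rm d}\mathcal{H}^{1}\le c\rr E'(\rr).
$$
By the Cauchy-Schwarz inequality and \eqref{assg} we get $E(\rr)\le c_{1}\sqrt{K}\rr E'(\rr)$. Hence $\rr^{-\omega}E(\rr)$ is nondecreasing, which is \eqref{a2}.

Finally let $y\in B_{r/2}$. By Poincar\'e's inequality, the averages of $V(Dw)$ on $B_{\rr}(y)$ and $B_{\rr/2}(y)$ differ by at most $cE(\rr)^{1/2}$. Summing over $\rr=2^{-j}r/4$, $j\ge0$, and using \eqref{a2}, we obtain
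$$
\snr{V(Dw(y))}\le\snr{(V(Dw))_{B_{r/4}(y)}}+c\omega^{-1}E(r/4)^{1/2}.
$$
Now \eqref{a3} follows from \eqref{a1}.
\end{proof}

No modulus of continuity for $\partial^{2}G$ is prescribed, so we cannot compare the second derivatives of two $G$-harmonic maps. Nevertheless, their localized energies can be compared.

\begin{lemma}\label{transfer}
Let $w,\tilde w$ be $G$-harmonic in $B_{r}$, and let $\eta\in C^{\infty}_{c}(B_{r/2})$ satisfy $r\snr{D\eta}+r^{2}\snr{D^{2}\eta}\le c$. Set $Y:=K\fint_{B_{r}}[\ell(Dw)^{p}+\ell(D\tilde w)^{p}]\dx$. There is $\gamma_{1}\equiv\gamma_{1}(p)\ge1$ such that
$$
\left|\int\eta\,e(w)\dx-\int\eta\,e(\tilde w)\dx\right|\le cY^{\gamma_{1}}\left(\fint_{B_{r}}\snr{V(Dw)-V(D\tilde w)}^{2}\dx\right)^{1/2}.
$$
\end{lemma}
\begin{proof}
Both sides are invariant under the scaling $w\mapsto w(x_{0}+r\,\cdot)/r$, so we take $r=1$. Set $\sigma:=\partial G(Dw)$ and $\tilde\sigma:=\partial G(D\tilde w)$. Since $D_{s}\sigma$ is divergence free,
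$$
\int\eta\,e(w)\dx=-\sum_{s}\int\langle D_{s}\sigma,D_{s}w\otimes D\eta\rangle\dx,
$$
and the same holds for $\tilde w$. We subtract the two identities and integrate by parts once:
\begin{align*}
\int\eta\,[e(w)-e(\tilde w)]\dx={}&\sum_{s}\int\langle\sigma-\tilde\sigma,D_{s}(D_{s}w\otimes D\eta)\rangle\dx\\
&-\sum_{s}\int\langle D_{s}\tilde\sigma,(D_{s}w-D_{s}\tilde w)\otimes D\eta\rangle\dx.
\end{align*}
We have $1\le K\le Y$, and $1\le\ell(Dw),\ell(D\tilde w)\le cY^{2/p}$ in $B_{1/2}$ by \eqref{a3}. Therefore \eqref{vv}, \eqref{assg} and \eqref{a1} give, for some $\gamma\equiv\gamma(p)\ge1$,
\begin{gather*}
\snr{\sigma-\tilde\sigma}+\snr{Dw-D\tilde w}\le cY^{\gamma}\snr{V(Dw)-V(D\tilde w)}\quad\mbox{in} \ B_{1/2},\\
\nr{Dw}_{W^{1,2}(B_{1/2})}+\nr{D\tilde\sigma}_{L^{2}(B_{1/2})}\le cY^{\gamma}.
\end{gather*}
The claim follows from H\"older's inequality, with $\gamma_{1}:=2\gamma$.
\end{proof}

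The comparison estimate uses only the lower bound in \eqref{assg}.

\begin{lemma}\label{comp}
There is $c_{2}\ge1$ with the following property. Let $v\in W^{1,p}(B_{r},\R^{N})$, and let $\sigma$ be a divergence free field on $B_{r}$ such that $\snr{\sigma-\partial G(Dv)}\le T\ell(Dv)^{p-1}$ for some $T\le1/c_{2}$. If $w\in v+W^{1,p}_{0}(B_{r},\R^{N})$ is $G$-harmonic, then
$$
\fint_{B_{r}}\snr{V(Dv)-V(Dw)}^{2}\dx\le cT^{2}\fint_{B_{r}}\ell(Dv)^{p}\dx,\qquad \fint_{B_{r}}\ell(Dw)^{p}\dx\le c\fint_{B_{r}}\ell(Dv)^{p}\dx.
$$
\end{lemma}
\begin{proof}
Both $\sigma$ and $\partial G(Dw)$ belong to $L^{p'}$, so they can be tested with $v-w$. With $\DD:=\ell(Dv)+\ell(Dw)$ we get
$$
\int_{B_{r}}\DD^{p-2}\snr{Dv-Dw}^{2}\dx\le c\int_{B_{r}}\langle\partial G(Dv)-\sigma,Dv-Dw\rangle\dx\le cT\int_{B_{r}}\DD^{p-1}\snr{Dv-Dw}\dx.
$$
Hence $\int_{B_{r}}\snr{V(Dv)-V(Dw)}^{2}\dx\le cT^{2}\int_{B_{r}}\DD^{p}\dx$. By \eqref{uv} we have $\DD^{p}\le c\ell(Dv)^{p}+c\snr{V(Dv)-V(Dw)}^{2}$. The last term can be reabsorbed if $T$ is small, and both estimates follow.
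\end{proof}

Integrands as in \eqref{assg} arise from \eqref{ass} by freezing and truncation.

\begin{lemma}\label{trunc}
Let $F$ satisfy \eqref{ass}, let $x_{0}\in\Omega$ and $M\ge1$. There is $G$ satisfying \eqref{assg} with $K=M^{q-p}$ and $\Lambda\equiv\Lambda(N,p,q,L)$, such that $G(z)=F(x_{0},z)$ for $\snr{z}\le M$.
\end{lemma}
\begin{proof}
Let $\eta$ be a smooth function on $\R^{N\times2}$, equal to one for $\snr{z}\le2$ and to zero for $\snr{z}\ge3$. Set
$$
G(z):=\eta(z/M)F(x_{0},z)+c_{0}M^{q}\psi(\snr{z}/M).
$$
For $2M\le\snr{z}\le3M$ the Hessian of the first term is bounded by $cM^{q-2}$. The second term is convex and vanishes for $\snr{z}\le M$. By \eqref{psi}, the eigenvalues of its Hessian are at most $cc_{0}K\ell(z)^{p-2}$, and they are at least $c_{0}K\ell(z)^{p-2}/c$ for $\snr{z}\ge2M$. So \eqref{assg} holds if $c_{0}$ is large.
\end{proof}

\section{Higher integrability}\label{hi}
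\subsection{Proof of Theorem \ref{t2}}
The proof takes five steps. We recall \eqref{theta}, and fix a ball $B\equiv B_{R}\Subset\Omega$ with
\begin{equation}\label{small}
R\le1,\qquad \FF(u,B)\le\eps_{*}.
\end{equation}
The number $\eps_{*}\equiv\eps_{*}(\data)\in(0,1)$ will be chosen in \emph{Step 3}. Every point of $\Omega$ is the center of such a ball.

\subsubsection*{Step 1: Approximation}
We first check that there is no Lavrentiev gap on $B$. Results of this kind are known, see \cite{elm,krs}; we give a short proof under our assumptions. Let $\phi_{\delta}$ be standard mollifiers, $u_{\delta}:=u*\phi_{\delta}$ and $g_{\delta}:=\ell(Du)*\phi_{\delta}$. Fix $x\in B$ and set $z:=Du_{\delta}(x)$, so that $\ell(z)\le g_{\delta}(x)$. By convexity,
$$
F(y,Du(y))\ge F(y,z)+\langle\partial F(y,z),Du(y)-z\rangle.
$$
We integrate this against $\phi_{\delta}(x-y)\,{\rm d}y$. As $Du-z$ has zero mean for this measure, we may replace $\partial F(y,z)$ by $\partial F(y,z)-\partial F(x,z)$. Moreover, $\eqref{ass}_{3}$ gives
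$$
\snr{F(x,z)-F(y,z)}\le\snr{F(x,0)-F(y,0)}+L\snr{x-y}^{\alpha}\ell(z)^{q}.
$$
It follows that, uniformly in $B$ as $\delta\to0$,
$$
F(\cdot,Du_{\delta})\le F(\cdot,Du)*\phi_{\delta}+3L\delta^{\alpha}g_{\delta}^{q}+o(1).
$$
By H\"older's inequality and the absolute continuity of the integral of $\ell(Du)^{p}$, we have $\delta^{n/p}\nr{g_{\delta}}_{L^{\infty}(B)}\to0$. Since $\alpha=n(q-p)/p$,
$$
\delta^{\alpha}\int_{B}g_{\delta}^{q}\dx\le\left(\delta^{n/p}\nr{g_{\delta}}_{L^{\infty}(B)}\right)^{q-p}\int_{B}g_{\delta}^{p}\dx\to0.
$$
Therefore $\limsup_{\delta\to0}\FF(u_{\delta},B)\le\FF(u,B)$. Now set
$$
F_{\delta}(x,z):=F(x,z)+\delta\left(1+\int_{B}\ell(Du_{\delta})^{q}\dx\right)^{-1}\ell(z)^{q},
$$
and let $v_{\delta}$ minimize $\int_{B}F_{\delta}(x,Dw)\dx$ in $u_{\delta}+W^{1,q}_{0}(B,\R^{N})$. By minimality, $\limsup_{\delta\to0}\FF(v_{\delta},B)\le\FF(u,B)$. So $\{v_{\delta}\}$ is bounded in $W^{1,p}$, and by lower semicontinuity every weak limit minimizes $\FF(\cdot,B)$ in $u+W^{1,p}_{0}(B,\R^{N})$. Strict convexity gives
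\begin{equation}\label{conv}
v_{\delta}\rightharpoonup u\quad\mbox{weakly in} \ \ W^{1,p}(B,\R^{N}).
\end{equation}
The integrands $F_{\delta}$ satisfy \eqref{ass} with $L$ replaced by a constant $c(\data)$. From now on we abbreviate
$$
v:=v_{\delta},\qquad \sigma:=\partial F_{\delta}(\cdot,Dv),\qquad U:=\ell(Dv)^{p/2}.
$$
Then $v\in W^{1,q}(B,\R^{N})$, $\diver\sigma=0$ in $B$ and, by \eqref{small}, for $\delta$ small
\begin{equation}\label{small2}
\int_{B}U^{2}\dx\le2L\eps_{*}.
\end{equation}
No constant in the rest of this section depends on $\delta$.

\subsubsection*{Step 2: Fractional Caccioppoli inequalities}
Let $B_{4r}\subset B$ be any ball, $\snr{h}\le r$ and $t\in[1,2]$. We claim that, with $c\equiv c(\data)$,
\begin{equation}\label{c1}
\int_{B_{r}}\snr{\tau_{h}U}^{2}\dx\le c\snr{h}^{t\alpha}\int_{B_{4r}}U^{2(1+t\theta)}\dx+c\left(\frac{\snr{h}}{r}\right)^{\min\{q,2\}}\int_{B_{4r}}U^{2(1+\theta)}\dx
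\end{equation}
and
\begin{equation}\label{c2}
\int_{B_{r}}\snr{\tau_{h}U}^{2}\dx\le c\left(\snr{h}^{\alpha}+\frac{\snr{h}}{r}\right)^{t}\int_{B_{4r}}U^{2(1+t\theta)}\dx.
\end{equation}
Note that $U^{2(1+t\theta)}=\ell(Dv)^{p+t(q-p)}$. Set $\DD(x):=\ell(Dv(x))+\ell(Dv(x+h))$ and split $\tau_{h}\sigma=X+f$, where
\begin{equation}\label{split}
\begin{cases}
\ X:=\mathbb{A}_{h}\tau_{h}Dv,\qquad \mathbb{A}_{h}(x):=\int_{0}^{1}\partial^{2}F_{\delta}(x,Dv+s\tau_{h}Dv)\,{\rm d}s\\
\ f(x):=\partial F_{\delta}(x+h,Dv(x+h))-\partial F_{\delta}(x,Dv(x+h)).
\end{cases}
\end{equation}
By \eqref{ass}, \eqref{vv} and the symmetry of $\mathbb{A}_{h}$,
\begin{equation}\label{xx}
\DD^{p-2}\snr{\tau_{h}Dv}^{2}+\DD^{2-q}\snr{X}^{2}\le c\langle X,\tau_{h}Dv\rangle,\quad \snr{X}\le c\DD^{q-1},\quad \snr{f}\le c\snr{h}^{\alpha}\DD^{q-1}.
\end{equation}
Take $\eta\in C^{\infty}_{c}(B_{2r})$ with $0\le\eta\le1$, $\eta=1$ on $B_{r}$ and $\snr{D\eta}^{2}+\snr{D^{2}\eta}\le c/r^{2}$. Testing $\diver\sigma=0$ with $\tau_{-h}(\eta^{2}\tau_{h}v)$ yields
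\begin{align*}
\mbox{(I)}&:=\int\eta^{2}\langle X,\tau_{h}Dv\rangle\dx\\
&=-\int\eta^{2}\langle f,\tau_{h}Dv\rangle\dx-\int\langle\tau_{h}\sigma,\tau_{h}v\otimes D(\eta^{2})\rangle\dx=:\mbox{(II)}+\mbox{(III)}.
\end{align*}
The integral (I) is finite, and it controls the left-hand side of \eqref{c1} by \eqref{vv}, \eqref{uv} and \eqref{xx}. For $a\ge0$, $b\in[0,1]$ and $\eps>0$ we have $ab\le\eps b^{2}+\eps^{1-t}a^{t}$. Choosing $a=Y\DD^{1-p}$ and $b=\eta\snr{\tau_{h}Dv}/\DD$, we get for every $Y\ge0$
\begin{equation}\label{young}
Y\eta\snr{\tau_{h}Dv}\le\eps\eta^{2}\DD^{p-2}\snr{\tau_{h}Dv}^{2}+\eps^{1-t}Y^{t}\DD^{p-t(p-1)}.
\end{equation}
With $Y=\snr{f}$ this gives
$$
\snr{\mbox{(II)}}\le\frac14\mbox{(I)}+c\snr{h}^{t\alpha}\int_{B_{4r}}U^{2(1+t\theta)}\dx.
$$
We turn to (III), and use that $\nr{\tau_{h}v}_{L^{q}(B_{2r})}\le\snr{h}\nr{Dv}_{L^{q}(B_{4r})}$. The contribution of $f$ is at most
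$$
\frac{c\snr{h}^{1+\alpha}}{r}\int_{B_{4r}}\ell(Dv)^{q}\dx\le c\left(\snr{h}^{2\alpha}+\frac{\snr{h}^{2}}{r^{2}}\right)\int_{B_{4r}}\ell(Dv)^{q}\dx.
$$
If $q\ge2$, by \eqref{xx} and H\"older's inequality the contribution of $X$ is at most
$$
\frac14\mbox{(I)}+\frac{c}{r^{2}}\int_{B_{2r}}\DD^{q-2}\snr{\tau_{h}v}^{2}\dx\le\frac14\mbox{(I)}+\frac{c\snr{h}^{2}}{r^{2}}\int_{B_{4r}}\ell(Dv)^{q}\dx.
$$
If $q<2$, then \eqref{xx} implies $\snr{X}^{q'}\le c\DD^{2-q}\snr{X}^{2}\le c\langle X,\tau_{h}Dv\rangle$. As $\eta^{q'}\le\eta^{2}$, Young's inequality bounds the contribution of $X$ by $\frac14\mbox{(I)}+c(\snr{h}/r)^{q}\int_{B_{4r}}\ell(Dv)^{q}\dx$. This proves \eqref{c1}.

For $q\ge2$, \eqref{c2} follows from \eqref{c1}. For $q<2$ we estimate (III) differently, as in \cite{cm,df}. We have $\tau_{h}\sigma=(h\cdot D)\bar\sigma$ with $\bar\sigma(x):=\int_{0}^{1}\sigma(x+sh)\,{\rm d}s$. Integrating by parts and using \eqref{young},
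\begin{align*}
\snr{\mbox{(III)}}&\le\frac{c\snr{h}}{r}\int_{B_{2r}}\snr{\bar\sigma}\left(\eta\snr{\tau_{h}Dv}+\frac{\snr{\tau_{h}v}}{r}\right)\dx\\
&\le\frac14\mbox{(I)}+c\left(\frac{\snr{h}}{r}\right)^{t}\int_{B_{2r}}\snr{\bar\sigma}^{t}\DD^{p-t(p-1)}\dx+\frac{c\snr{h}^{2}}{r^{2}}\int_{B_{4r}}\ell(Dv)^{q}\dx.
\end{align*}
Here $p-t(p-1)\ge2-p>0$ and $\snr{\sigma}\le c\ell(Dv)^{q-1}$. So, by the inequalities of H\"older and Jensen, the middle integral is at most $c\int_{B_{4r}}\ell(Dv)^{p+t(q-p)}\dx$. This proves \eqref{c2}.

\subsubsection*{Step 3: The $L^{q}$-bound}
We call an exponent $s\ge1$ \emph{admissible} if for every $\rr<R$ there is a bound $\nr{U}_{L^{2s}(B_{\rr})}\le c(\data,s,\rr,R)$, where $B_{\rr}$ is concentric with $B$. In this step we show that $1+\theta$ is admissible.

Let $B_{8r}\subset B$ be any ball, and set
$$
Y:=\fint_{B_{8r}}U^{2(1+\theta)}\dx,\qquad \mathcal{S}:=\fint_{B_{r}}U^{2}\dx\stackrel{\eqref{small2}}{\le}c\eps_{*}r^{-n}.
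$$
By \eqref{c1} with $t=1$, Lemma \ref{weak} applies with
$$
A_{1}=cr^{\alpha}Y,\qquad 2a_{1}=\alpha,\qquad A_{2}=cY,\qquad 2a_{2}=\min\{q,3/2\}.
$$
Together with Chebyshev's inequality, it gives
$$
\fint_{B_{r}}U^{2(1+\theta)}\dx\le c\sum_{i=1}^{2}\int_{0}^{\infty}\mu^{\theta}\min\left\{\frac{\mathcal{S}}{\mu},\left(\frac{A_{i}}{\mu}\right)^{\chi(a_{i})}\right\}{\rm d}\mu\le c\sum_{i=1}^{2}A_{i}^{\varkappa_{i}}\mathcal{S}^{1+\theta-\varkappa_{i}},
$$
where $\varkappa_{i}:=\alpha/(2a_{i})$. The integrals converge because $\chi(a_{i})>1+\theta$, and they are computed by splitting at the point where the two entries of the minimum agree.

Now $\varkappa_{1}=1$, so the first term is $cr^{\alpha}\mathcal{S}^{\theta}Y\le c\eps_{*}^{\theta}Y$. Since $\varkappa_{2}<1$, Young's inequality applies to the second. Thus
$$
\int_{B_{r}}U^{2(1+\theta)}\dx\le c\eps_{*}^{\theta}\int_{B_{8r}}U^{2(1+\theta)}\dx+c(\data,\eps_{*})r^{-\gamma},
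$$
with $c,\gamma\equiv c,\gamma(\data)$. Given $\rr<\rr'\le R$, we cover $B_{\rr}$ with at most $cr^{-n}$ balls of radius $r=(\rr'-\rr)/8$ centered in $B_{\rr}$, in such a way that the balls enlarged eight times have overlap at most $c(n)$. Summing, and then fixing $\eps_{*}\equiv\eps_{*}(\data)$ small enough, we obtain
$$
\int_{B_{\rr}}U^{2(1+\theta)}\dx\le\frac12\int_{B_{\rr'}}U^{2(1+\theta)}\dx+\frac{c}{(\rr'-\rr)^{\gamma+n}}.
$$
As $v\in W^{1,q}(B,\R^{N})$, Lemma \ref{iter} shows that $1+\theta$ is admissible.

\subsubsection*{Step 4: Reaching the Sobolev exponent}
Suppose that $1+t\theta$ is admissible for some $t\in[1,2]$. Then \eqref{c2} gives local bounds $\nr{\tau_{h}U}_{L^{2}}^{2}\le c\snr{h}^{t\alpha}$. By Lemma \ref{weak}, every $s$ with $s(1-t\theta)<1$ is admissible. This includes $s=1+(t+\theta)\theta$. Starting from $t=1$, we reach $t=2$ in finitely many steps, and conclude that
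\begin{equation}\label{sob}
\mbox{every $s$ such that $s(1-2\theta)<1$ is admissible.}
\end{equation}
If $\alpha=1$, this is the range \eqref{range} for $d=ps$. In that case Theorem \ref{t2} follows from \eqref{conv}.

\subsubsection*{Step 5: Exit time and self-improvement}
Let $\alpha<1$, so that $\chi(\alpha)=1/(1-2\theta)$. Set $m:=1+2\theta$, and let $\bar s$ be the supremum of the admissible exponents. By \eqref{sob}, $\bar s>m$. Fix $s\in(m,\bar s)$, $k>0$, $a\in(0,1)$ and $\rr<\rr'<R$. In this step constants may also depend on these numbers and on $R$.

Since $s$ is admissible, H\"older's inequality provides $r_{\lambda}:=c\lambda^{-s/n}$ such that
$$
\fint_{B_{r}(x)}U^{2m}\,{\rm d}y\le\lambda^{m}\qquad\mbox{for all} \ \ x\in B_{\rr}, \ \ r_{\lambda}\le r\le\rr'-\rr.
$$
We take $\lambda\ge1$ so large that $40r_{\lambda}\le\rr'-\rr$. For almost every point $x$ of
$$
\mathcal{E}_{\lambda}:=B_{\rr}\cap\{U^{2}>\lambda^{1+k}\},
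$$
the above average exceeds $\lambda^{m}$ when $r$ is small. So there is a largest radius $r_{x}\le r_{\lambda}$ at which it equals $\lambda^{m}$. By Vitali's lemma we find disjoint balls $B^{i}:=B_{r_{x_{i}}}(x_{i})$ such that the balls $5B^{i}$ cover almost all of $\mathcal{E}_{\lambda}$, and
\begin{equation}\label{exit}
\fint_{B^{i}}U^{2m}\dx=\lambda^{m},\qquad \fint_{40B^{i}}U^{2m}\dx\le\lambda^{m}.
\end{equation}
The first relation and H\"older's inequality give $\lambda^{s}\snr{B^{i}}\le\int_{B^{i}}U^{2s}\dx$. Hence $\sum_{i}\snr{B^{i}}\le c\lambda^{-s}$.

Let $b=2\theta$; when $q\ge2$ we also allow the choice $b=\theta$. We use \eqref{c2} in the first case and \eqref{c1} in the second, both with $t=2$ and on the ball $10B^{i}$. In view of \eqref{exit}, Lemma \ref{weak} applies on $5B^{i}$ with
$$
A_{1}=cr_{\lambda}^{2\alpha}\lambda^{m}=c\lambda^{1-2\theta(s-1)},\qquad a_{1}=\alpha,\qquad A_{2}=c\lambda^{1+b},\qquad a_{2}=a.
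$$
Taking $\mu=\lambda^{1+k}$ and summing over $i$, we obtain $\snr{\mathcal{E}_{\lambda}}\le c\mu^{-\Gamma(s)}$, where
$$
\Gamma(s):=\frac{1}{1+k}\left(s+\min\left\{\frac{k+2\theta(s-1)}{1-2\theta},\ \chi(a)(k-b)\right\}\right).
$$
So every exponent below $\Gamma(s)$ is admissible, that is, $\Gamma(s)\le\bar s$. If $\bar s<\infty$, letting $s\to\bar s$ gives $\Gamma(\bar s)\le\bar s$. On the other hand, $\Gamma(\bar s)>\bar s$ holds precisely when
$$
k\left[\bar s(1-2\theta)-1\right]<2\theta(\bar s-1)\qquad\mbox{and}\qquad k\left(1-\frac{\bar s}{\chi(a)}\right)>b.
$$
These two inequalities can be met, with $a$ close to one and a suitable $k$, as soon as
\begin{equation}\label{gain}
\frac{(n-2)\bar s}{n}<1\quad\mbox{and}\quad b\left[\bar s(1-2\theta)-1\right]<2\theta(\bar s-1)\left(1-\frac{(n-2)\bar s}{n}\right).
\end{equation}
We conclude that either $\bar s=\infty$ or \eqref{gain} fails.

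For $b=2\theta$, condition \eqref{gain} is equivalent to $(n-2)(\bar s-1)<2\alpha$. Thus every $s$ with $(n-2)(s-1)<2\alpha$ is admissible. In particular,
\begin{equation}\label{all}
n=2\ \Longrightarrow\ \nr{\ell(Dv)}_{L^{d}(B_{\rr})}\le c(\data,d,\rr,R)\quad\mbox{for all} \ \ d<\infty, \ \rr<R.
\end{equation}
If $n=3$ and $p\ge2$ we can take $b=\theta$. Then \eqref{gain} holds whenever $\bar s\le3/2$, because the right-hand side of its second inequality is at least $\theta(\bar s-1)$. Hence $\bar s>3/2$.

By \eqref{conv}, $Du\in L^{ps}_{\loc}(B,\R^{N\times n})$ for every admissible $s$. Together with Morrey's embedding, this proves Theorem \ref{t2}. \qed

\section{Schauder estimates in the plane}\label{sch}
\subsection{Proof of Theorem \ref{t1}}
Here $n=2$, so that $q-p\le p/2$. We keep the ball $B\equiv B_{R}$, the integrand $F_{\delta}$, the map $v\equiv v_{\delta}$ and the field $\sigma$ of Section \ref{hi}.

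\subsubsection*{Step 1: A qualitative criterion}
Let $\tilde v$ belong to $W^{1,d}_{\loc}$ for all $d<\infty$ on a planar open set, and let $\diver\tilde\sigma=0$ there. Assume that for every point $x_{0}$ there is an integrand $G$ satisfying \eqref{assg} and
\begin{equation}\label{crit}
\snr{\tilde\sigma(x)-\partial G(D\tilde v(x))}\le c\snr{x-x_{0}}^{\alpha}\ell(D\tilde v(x))^{p-1},
\end{equation}
with $\Lambda$, $K$, $c$ independent of $x_{0}$. We claim that $D\tilde v$ is locally H\"older continuous.

Indeed, let $w$ be $G$-harmonic in a small ball $B_{r}(x_{0})$, with the boundary values of $\tilde v$. Let $\rr\le r/2$ and $\eps>0$. By Poincar\'e's inequality and Lemmas \ref{auto} and \ref{comp},
\begin{align*}
\fint_{B_{\rr}}\snr{V(D\tilde v)-(V(D\tilde v))_{B_{\rr}}}^{2}\dx&\le c\int_{B_{\rr}}e(w)\dx+c\fint_{B_{\rr}}\snr{V(D\tilde v)-V(Dw)}^{2}\dx\\
&\le c\left[\left(\frac{\rr}{r}\right)^{\omega}+\left(\frac{r}{\rr}\right)^{2}r^{2\alpha}\right]r^{-\eps},
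\end{align*}
locally uniformly in $x_{0}$. Here $c$ depends also on $K$, $\eps$ and $\tilde v$, and we used that $\fint_{B_{r}}\ell(D\tilde v)^{p}\dx\le cr^{-\eps}$. For $\rr=r^{1+\alpha/2}$ and $\eps=\alpha\omega/4$, the right-hand side is bounded by a positive power of $\rr$. By Campanato's criterion $V(D\tilde v)$ is locally H\"older continuous, and so is $D\tilde v$.

For fixed $\delta$, the integrands $G:=F_{\delta}(x_{0},\cdot)$ satisfy \eqref{assg} and \eqref{crit} with $\tilde v=v$, with $p$ replaced by $q$, with $K=1$, and with $\Lambda$ depending on $\delta$. Recalling \eqref{all}, we deduce that $Dv$ is continuous in $B$. In the next two steps we bound it independently of $\delta$.

\subsubsection*{Step 2: Comparison maps and decay of the energy}
Fix $R/2\le\rr<\rr'\le3R/4$ and $x_{0}\in B_{\rr}$, and set
$$
M:=\sup_{B_{\rr'}}\ell(Dv),\qquad K:=M^{q-p}.
$$
Let $G$ be the integrand given by Lemma \ref{trunc} for $F_{\delta}$, $x_{0}$ and $M$. In $B_{\rr'}$ we have
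$$
\snr{\sigma(x)-\partial G(Dv(x))}\le LK\snr{x-x_{0}}^{\alpha}\ell(Dv(x))^{p-1}.
$$
With $\gamma_{1}$ and $c_{2}$ as in Lemmas \ref{transfer} and \ref{comp}, we define for $j\ge0$
$$
\gamma_{2}:=\frac{q(1+\gamma_{1})}{\alpha},\qquad r_{j}:=\frac{4^{-j}(\rr'-\rr)}{(Lc_{2})^{1/\alpha}M^{\gamma_{2}}},\qquad B^{j}:=B_{r_{j}}(x_{0})\subset B_{\rr'}.
$$
Let $w_{j}\in v+W^{1,p}_{0}(B^{j},\R^{N})$ be $G$-harmonic. As $LKr_{j}^{\alpha}\le1/c_{2}$, Lemma \ref{comp} gives $\fint_{B^{j}}\ell(Dw_{j})^{p}\dx\le cM^{p}$ and
\begin{equation}\label{dj}
\mathtt{d}_{j}:=\left(\fint_{B^{j}}\snr{V(Dv)-V(Dw_{j})}^{2}\dx\right)^{1/2}\le cM^{q}r_{j}^{\alpha}\le cM^{-q\gamma_{1}}4^{-j\alpha}.
\end{equation}
Fix $\eta\in C^{\infty}_{c}(B_{1/2}(0))$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/4}(0)$. Set
$$
\eta_{j}(x):=\eta\left(\frac{x-x_{0}}{r_{j}}\right),\qquad E_{j}:=\int\eta_{j}\,e(w_{j})\dx.
$$
Both $w_{j}$ and $w_{j+1}$ are $G$-harmonic in $B^{j+1}$. Lemma \ref{transfer} applies there with $Y\le cKM^{p}=cM^{q}$, and yields
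$$
E_{j+1}\le\int\eta_{j+1}\,e(w_{j})\dx+cM^{q\gamma_{1}}(\mathtt{d}_{j}+\mathtt{d}_{j+1})\stackrel{\eqref{dj}}{\le}\int_{B_{r_{j}/8}(x_{0})}e(w_{j})\dx+c4^{-j\alpha}.
$$
Since $\eta_{j}=1$ on $B_{r_{j}/4}(x_{0})$, estimate \eqref{a2} turns this into
$$
E_{j+1}\le2^{-\omega}E_{j}+c4^{-j\alpha},\qquad \omega=\frac{\alpha}{c_{1}\sqrt{K}}\le\alpha.
$$
Note that no constant multiplies $2^{-\omega}$. By induction,
\begin{equation}\label{dec}
E_{j}\le c\,2^{-\omega j}(E_{0}+1),\qquad c\equiv c(\data).
\end{equation}
To bound $E_{0}$ we use \eqref{a1}. Where $\ell(Dw_{0})>2\ell(Dv)$, we have $\ell(Dw_{0})^{p}\le c\snr{V(Dv)-V(Dw_{0})}^{2}$ by \eqref{uv}. Therefore
\begin{equation}\label{e0}
E_{0}+1\le c\fint_{B^{0}}\ell(Dv)^{q}\dx+cK\mathtt{d}_{0}^{2}\stackrel{\eqref{dj}}{\le}c\fint_{B^{0}}\ell(Dv)^{q}\dx.
\end{equation}

\subsubsection*{Step 3: The Lipschitz bound}
As $\eta_{j}=1$ on $B^{j+1}$, Poincar\'e's inequality gives
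$$
\left(\fint_{B^{j+1}}\snr{V(Dv)-(V(Dv))_{B^{j+1}}}^{2}\dx\right)^{1/2}\le c\mathtt{d}_{j}+cE_{j}^{1/2}.
$$
We sum over $j$, using \eqref{dj}-\eqref{e0} and the continuity of $Dv$:
$$
\snr{V(Dv(x_{0}))}\le\snr{(V(Dv))_{B^{1}}}+c\sum_{j\ge0}\left(\mathtt{d}_{j}+E_{j}^{1/2}\right)\le\frac{c}{\omega}\left(\fint_{B^{0}}\ell(Dv)^{q}\dx\right)^{1/2}.
$$
Here $1/\omega\le cM^{(q-p)/2}\le cM^{p/4}$. Set $d:=8\gamma_{2}/p$, which depends only on $\data$. By H\"older's inequality and \eqref{all},
$$
\left(\fint_{B^{0}}\ell(Dv)^{q}\dx\right)^{1/2}\le cr_{0}^{-1/d}\nr{\ell(Dv)}_{L^{qd}(B_{3R/4})}^{q/2}\le\frac{c(\data,R)M^{p/8}}{(\rr'-\rr)^{1/d}}.
$$
Let $\mathcal{Z}(\rr):=\sup_{B_{\rr}}\ell(Dv)^{p/2}$, which is finite by \emph{Step 1}. Since $x_{0}\in B_{\rr}$ is arbitrary and $\ell(z)^{p/2}\le c(1+\snr{V(z)})$, we have proved that
$$
\mathcal{Z}(\rr)\le\frac{c\mathcal{Z}(\rr')^{3/4}}{(\rr'-\rr)^{1/d}}\le\frac12\mathcal{Z}(\rr')+\frac{c}{(\rr'-\rr)^{4/d}}.
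$$
Lemma \ref{iter} gives $\mathcal{Z}(R/2)\le c(\data,R)$. By \eqref{conv} we conclude that $\nr{Du}_{L^{\infty}(B_{R/2})}\le c(\data,R)$.

\subsubsection*{Step 4: Conclusions}
Being locally Lipschitz, $u$ solves $\diver\partial F(x,Du)=0$. On $B_{R/2}$ we apply \emph{Step 1} to $\tilde v=u$, with the integrands given by Lemma \ref{trunc} for $M=\nr{\ell(Du)}_{L^{\infty}(B_{R/2})}$. It follows that $Du$ is continuous in $\Omega$.

Now define $\mathbb{A}_{h}$ and $f$ as in \eqref{split}, with $F$ and $u$ in place of $F_{\delta}$ and $v$. Then
$$
\diver(\mathbb{A}_{h}D\tau_{h}u)=-\diver f.
$$
On compact subsets and for small $h$, the tensors $\mathbb{A}_{h}$ are uniformly elliptic, equibounded and equicontinuous, while $\snr{f}+\snr{\tau_{h}u}\le c\snr{h}^{\alpha}$. The interior $L^{d}$-estimates for linear systems with continuous coefficients \cite[Chapter 7]{gm} give local bounds $\nr{\tau_{h}Du}_{L^{d}}\le c\snr{h}^{\alpha}$ for every $d<\infty$. Hence $Du\in W^{\beta,d}_{\loc}$ for all $\beta<\alpha$ and $d<\infty$. The embedding of $W^{\beta,d}$ into $C^{0,\beta-2/d}$ for $\beta d>2$, see \cite{dpv}, completes the proof. \qed

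\section{Optimality of the gap bound}\label{cex}
\subsection{Proof of Theorem \ref{t3}}
We identify $\R^{n}$ with a subspace of $\R^{N}$, and $n\times n$ matrices with $N\times n$ matrices whose last rows vanish. We write $r:=\snr{x}$ and $\nu:=x/r$, and $I$ is the $n\times n$ identity matrix.

\subsubsection*{Step 1: A singular map and a divergence free field}
For $\kappa\in(0,n/p)$ and $k\in(0,n)$ set
$$
u(x):=r^{-\kappa}x,\qquad Z:=I-\kappa\,\nu\otimes\nu,\qquad S_{k}:=(n-1-k)I+k\,\nu\otimes\nu.
$$
Then $u\in W^{1,p}(B_{1},\R^{N})$, $Du=r^{-\kappa}Z$, and
\begin{equation}\label{sz}
\langle S_{k},I\rangle=(n-1)(n-k),\qquad \langle S_{k},Z\rangle=(n-1)(n-k-\kappa).
\end{equation}
Away from the origin we have $\diver(r^{-k}I)=-kr^{-k-1}\nu$ and $\diver(r^{-k}\nu\otimes\nu)=(n-1-k)r^{-k-1}\nu$. Hence $r^{-k}S_{k}$ is divergence free there. Moreover $S_{k}\nu=(n-1)\nu$, and $\nu$ has zero mean on spheres. So, for smooth $\varphi$,
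$$
\int_{\partial B_{\eps}}\langle\eps^{-k}S_{k}\nu,\varphi\rangle\,{\rm d}\mathcal{H}^{n-1}=O(\eps^{n-k})\to0.
$$
Therefore
\begin{equation}\label{divs}
\diver(r^{-k}S_{k})=0\qquad\mbox{in the sense of distributions in} \ \ B_{1}.
\end{equation}

\subsubsection*{Step 2: Irregular minimizers}
The assumption $q/p>1+\alpha/n$ means that $\alpha/(q-p)<n/p$. So we can choose $\kappa<n/p$ such that
\begin{equation}\label{kap}
\kappa\ge\frac{\alpha}{q-p},\qquad \kappa d\ge n,\qquad \kappa>1 \ \ \mbox{if} \ \ p<n.
\end{equation}
Then $Du\notin L^{d}$ near the origin, and $u$ is unbounded there if $p<n$. We build an integrand for which $u$ is a minimizer.

Take $k:=\kappa(p-1)$. By \eqref{sz}, $\langle S_{k},Z\rangle=(n-1)(n-\kappa p)>0$. Thus, for a large constant $c_{0}$, the field
$$
P:=c_{0}S_{k}-\snr{Z}^{p-2}Z
$$
satisfies $\langle P,Z\rangle>0$. Both $\snr{Z}$ and $\langle P,Z\rangle$ are independent of $\nu$. The formula
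$$
\mathcal{N}(\nu,z):=2\left(\frac{\langle P,z\rangle^{2}}{\langle P,Z\rangle^{2}}+\left|z-\frac{\langle z,Z\rangle}{\snr{Z}^{2}}Z\right|^{2}\right)^{1/2}
$$
defines a Euclidean norm on $\R^{N\times n}$ that depends smoothly on $\nu$. It satisfies $\mathcal{N}(\nu,Z)=2$ and $\partial\mathcal{N}(\nu,Z)=2P/\langle P,Z\rangle$.

Let $g\colon[0,\infty)\to[0,\infty)$ be smooth, with $g'>0$, $g(s)=s/2$ near zero and $g(s)=s^{p-1}$ for $s\ge1$. With $\psi$ as in \eqref{psi}, we define
$$
F(x,z):=1+\int_{0}^{\snr{z}}g(s)\,{\rm d}s+\Psi(x,z),\qquad \Psi(x,z):=\frac{\langle P,Z\rangle}{2\psi'(2)}\,r^{-\kappa p}\,\psi\left(r^{\kappa}\mathcal{N}(\nu,z)\right),
$$
and $\Psi(0,z):=0$. The function $\Psi$ is convex in $z$ and vanishes unless $\snr{z}\ge r^{-\kappa}/c$. In particular, it is smooth on $B_{1}\times\R^{N\times n}$. By \eqref{psi}, on its support we have
$$
\Psi\le c\snr{z}^{p},\quad \snr{\partial\Psi}\le c\snr{z}^{p-1},\quad \snr{\partial^{2}\Psi}\le c\snr{z}^{p-2},\quad \snr{D_{x}\partial\Psi}\le\frac{c\snr{z}^{p-1}}{r}\le c\snr{z}^{p-1+1/\kappa}.
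$$
So $\eqref{ass}_{1,2}$ hold, even with $p$ in place of $q$. Furthermore,
$$
\snr{\partial F(x,z)-\partial F(y,z)}\le c\snr{z}^{p-1}\min\left\{1,\snr{x-y}\snr{z}^{1/\kappa}\right\}\le c\snr{x-y}^{\alpha}\snr{z}^{p-1+\alpha/\kappa},
$$
which gives $\eqref{ass}_{3}$ by \eqref{kap}. Finally, $\snr{Du}\ge1$ in $B_{1}$, and therefore
$$
\partial F(x,Du)=r^{-k}\left(\snr{Z}^{p-2}Z+P\right)=c_{0}r^{-k}S_{k}.
$$
This field belongs to $L^{p'}(B_{1})$, because $kp'=\kappa p<n$, and it is divergence free by \eqref{divs}. Every competitor with finite energy belongs to $W^{1,p}$. By convexity, $u$ is a local minimizer of $\FF(\cdot)$.

\subsubsection*{Step 3: The Lavrentiev phenomenon}
Let $q\ge2$. This time we choose
$$
\frac{n+\alpha}{q}<\kappa<\frac{n}{p},\qquad k:=n-\kappa,
$$
and we take $S:=S_{k}$ in \eqref{dp}. The field $S$ is smooth off the origin and homogeneous of degree zero. Hence $\eqref{ass}_{1,2}$ hold. The $z$-gradient of the second term in \eqref{dp} is bounded by $cr^{\alpha}\ell(z)^{q-1}$, and its $x$-derivative by $cr^{\alpha-1}\ell(z)^{q-1}$. This gives $\eqref{ass}_{3}$.

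Let $u_{0}(x):=tx$ with $t\ge1$. Then $tu\in u_{0}+W^{1,p}_{0}(B_{1},\R^{N})$, and $\langle S,Du\rangle=0$ by \eqref{sz}. Therefore
\begin{equation}\label{up}
\FF(tu,B_{1})\le ct^{p}.
\end{equation}
On the other hand, let $w\in u_{0}+W^{1,p}_{0}(B_{1},\R^{N})$ be of class $W^{1,q}$ near the origin. The lower bound on $\kappa$ says that $(k+\alpha/q)q'<n$. So $r^{-k}S\in L^{q'}(B_{1})$, and this field is smooth away from the origin. We may thus test \eqref{divs} with $w-u_{0}$. By \eqref{sz} and H\"older's inequality,
\begin{align*}
t(n-1)\kappa\int_{B_{1}}r^{-k}\dx&=\int_{B_{1}}r^{-k}\langle S,Dw\rangle\dx\\
&\le\left(\int_{B_{1}}r^{-(k+\alpha/q)q'}\dx\right)^{1/q'}\left(\int_{B_{1}}r^{\alpha}\snr{\langle S,Dw\rangle}^{q}\dx\right)^{1/q}.
\end{align*}
Hence $\FF(w,B_{1})\ge t^{q}/c$. For $t$ large, comparison with \eqref{up} proves \eqref{lav}, and shows that the minimizer is not of class $W^{1,q}$ near the origin. \qed

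\end{document}
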